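# Resonant tori need not survive: a counterexample to uniform persistence of lower-dimensional KAM tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** A resonant torus of an integrable Hamiltonian, with $r$ Diophantine frequencies and $s$ resonances, is foliated by invariant $r$-tori. A long-standing conjecture says that, in the convex case, some of these survive every sufficiently small perturbation. This is known for $r=1$ and for $s=1$. We show that it fails whenever $r,s\ge2$, in the following sense. For every Diophantine frequency there are open sets of arbitrarily small analytic perturbations having no invariant torus of that frequency within a prescribed Hölder bound. For forced rotators with $C^\infty$-small potentials, we show that every solution can be made to leave every ball of a fixed radius.

## 1. The problem and the results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $(\alpha,\beta,A,B)\in\mathbb T^r\times\mathbb T^s\times\mathbb R^r\times\mathbb R^s$. Consider

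$$h=\omega\cdot A+\tfrac12A\cdot SA+\tfrac12|B|^2,\qquad |\omega\cdot k|\ge c_0|k|^{-\tau}\quad(0\ne k\in\mathbb Z^r),\tag{1}$$

where $S$ is a real symmetric matrix. The choice $S=I$ is the convex model of Gallavotti and Gentile [GG1], and $S=0$ describes quasi-periodically forced rotators. The resonant torus $\{A=B=0\}$ is foliated by the invariant tori $\{\beta=\text{const}\}$.

Kappeler and Pöschel [KP] record the long-standing conjecture that at least $s+1$ of these tori always survive a small perturbation. Corsi and Gentile [CG2] single out the problem of finding at least one surviving torus, with the given frequency, when $h$ is convex. They note that it is open for $s\ge2$, although assumptions on the perturbation "are commonly believed to be unnecessary".

### Previous results

* **Under a non-degeneracy condition on the perturbation.** Hyperbolic tori survive (Treshchev [T]; see also [GG1]). Elliptic and mixed tori survive for most parameter values [CW, CKLY, GG2]. The paper [QLY] allows the non-degeneracy to appear at any finite order.
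* **For arbitrary perturbations.** Survival is known for $r=1$ (Bernstein and Katok [BK]) and for $s=1$ (Cheng [C]). For $s=1$ and non-convex $h$, see [CG1, PK, CFG].
* **For $r,s\ge2$ without non-degeneracy.** Survival is known for $S=0$ and analytic potentials that are even in $\alpha$ [CG2]. The preprint [Tr] is discussed below.

### New results

An **$\omega$-torus** of a Hamiltonian is a continuous map $\Gamma(\psi)=(\alpha,\beta,A,B)(\psi)$, $\psi\in\mathbb R^r$, such that:

* the functions $\alpha(\psi)-\psi,\ \beta,\ A,\ B$ are $2\pi$-periodic, and $|A_i|,|B_i|\le1$;
* $t\mapsto\Gamma(\psi+\omega t)$ solves Hamilton's equations for every $\psi$.

It is **of class $(\gamma,M)$** if every component $u$ of these periodic functions satisfies $|u(\psi)-u(\psi')|\le M|\psi-\psi'|^\gamma$.

This is a weak requirement. KAM iterations and resummations produce tori that are bounded in a fixed complex strip, hence of class $(\gamma,M)$ with fixed $M$. So is any family that converges in $C^\gamma$ to an unperturbed torus.

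Write $\|f\|_\rho$ for the supremum of $|f|$ on the complex domain $|\mathrm{Im}\,\alpha_i|,|\mathrm{Im}\,\beta_i|,|A_i|,|B_i|<\rho$.

**Theorem A.** *Let $r,s\ge2$ and let $h$ be as in (1). For all $\gamma\in(0,1)$, $M>0$, $\rho\ge2$ and $\epsilon>0$ there is a real function $f(\alpha,\beta,B)$ with $\|f\|_\rho<\epsilon$ such that $h+f$ has no $\omega$-torus of class $(\gamma,M)$. One can take $f$ to be a trigonometric polynomial in the angles and a polynomial in $B$. The conclusion holds throughout a $C^1$-neighbourhood of $f$.*

Combined with [BK] and [C], this settles the uniform problem for the convex model: *a torus with uniform bounds survives all sufficiently small analytic perturbations if and only if $r=1$ or $s=1$.*

**Corollary.**

1. *Let $r,s\ge2$. In every Gevrey class of index greater than $1$ there is a single function $f$ with the following property. For every $(\gamma,M)$, the Hamiltonian $h+4^{-j}f$ has no $\omega$-torus of class $(\gamma,M)$ when $j$ is large.*
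2. *Let $r,s\ge4$ and let $S$ be diagonal. There is a curve $\varepsilon\mapsto f_\varepsilon$ of analytic functions, $C^\infty$ for the norm $\|\cdot\|_\rho$ and with $f_0=0$, with the following property. For every $(\gamma,M)$, the Hamiltonian $h+f_\varepsilon$ has no $\omega$-torus of class $(\gamma,M)$ for any sufficiently small $\varepsilon\neq0$.*

For forced rotators, with smallness measured in $C^\infty$, the Hölder condition can be dropped and the perturbation can be a potential.

**Theorem B.** *Let $r,s\ge2$ and let $\omega$ have rationally independent components. There are $c_*>0$ and real trigonometric polynomials $f_j(\alpha,\beta)\to0$ in $C^\infty$ such that no solution of*
$$\ddot\beta=-\partial_\beta f_j(\alpha_0+\omega t,\beta),\qquad \alpha_0\in\mathbb T^r,$$
*stays in a ball of radius $c_*$ for all $t\ge0$.*

### Scope

Theorem A does not exclude tori with Hölder constant larger than $M$. Some restriction is already implicit in the conjectured count: every pendulum libration of frequency $\omega\cdot k$ gives an $\omega$-torus of $h+\varepsilon\cos\beta_1$.

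Two weaker questions are not decided here. One concerns a fixed *analytic* $f$, with a threshold on $\varepsilon$ that depends on $f$ and not only on its norm. The other concerns survival for most $\omega$ once $f$ is fixed.

For negative definite $S$, the preprint [Tr] asserts persistence for every $s$. Its iteration (Proposition A there) would give tori bounded in a fixed strip, which Theorem A rules out. The normal form used there has no term bilinear in $\beta$ and $B$. The antisymmetric part of such a term is the magnetic field on which our examples rest.

### The mechanism

The torus that survives for all small $\varepsilon$ is normally found at a maximum of an effective potential, where it has no normal frequency that could resonate with $\omega$. For $s\ge2$ the effective system can contain a magnetic field, which gives even a maximum a normal frequency.

Suppose every equilibrium carried an exactly harmonic oscillation of frequency $\omega\cdot\nu$. Then an arbitrarily weak forcing at that frequency would destroy all the corresponding tori. In $C^\infty$ this can be arranged with cut-offs, and this gives Theorem B.

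An analytic forcing is exponentially small in $|\nu|$, so even a slight anharmonicity saturates the resonance. The main work is therefore to construct an analytic Hamiltonian in which every equilibrium lies on a family of orbits of constant period, up to an error smaller than the forcing.

We use two classical tools: Lyapunov–Schmidt reduction in loop space, as in Moser [M], and optimal truncation in the manner of Nekhoroshev and Neishtadt [N]. The effective magnetic field in Section 8 is that of the rotating saddle [KL].

## 2. Constants and a rigidity lemma

Increase $\tau$ so that $\tau\ge r+1$. Put $\kappa=\gamma/(\gamma+2\tau+r)$ and choose integers

$$n\ \text{even},\quad n-1\ge\frac2\kappa;\qquad \ell\ge2+\frac{2(\tau+1)}\kappa;\qquad L\ \text{even},\quad L>\max(D,2\ell).$$

Here $D=D(n)\ge6n$ is given by Lemma 3. In particular $(L-1)\kappa>4$ and $\gamma(L-2)>\tau$.

We shall then fix constants $\eta_0,\sigma_*,\Lambda$, in this order, and finally let a parameter $\mu$ tend to $0$. Constants $C,c>0$ never depend on $\mu$. We write $\partial_\omega=\omega\cdot\partial_\psi$ for the derivative along the flow, $\langle\cdot\rangle$ for the mean, and $\operatorname{osc}$ for the diameter of the range.

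**Lemma 1.** *Let $u:\mathbb T^r\to\mathbb C$ have $\gamma$-Hölder constant at most $M'$, and let $0<e\le1$.*

*(a) If $|\partial_\omega u|\le e$ or $|\partial_\omega^2u|\le e$, then $\operatorname{osc}u\le Ce^\kappa$.*

*(b) Suppose $|\omega\cdot k+\eta_0|\ge c(1+|k|)^{-\tau}$ for all $k\in\mathbb Z^r$. If $|\partial_\omega u+i\eta_0u|\le e$, then $\sup|u|\le Ce^\kappa$.*

*The constant $C$ depends only on $M',\gamma,r$ and the Diophantine constants.*

*Proof.* The Fejér mean of order $N$ differs from $u$ by at most $CN^{-\gamma}$. It has $O(N^r)$ Fourier coefficients. Each is $O(eN^{2\tau})$, except for the constant term in case (a). Take $N=\lceil e^{-\kappa/\gamma}\rceil$. ∎

## 3. A magnetic Hamiltonian

Let $m$ be a real $\pi$-periodic trigonometric polynomial with $m(\theta)=\theta+O(\theta^{L+1})$. For example, evaluate a Taylor polynomial of $\frac12\arcsin$ at $\sin2\theta$. With $(P,p)$ conjugate to $(\theta,q)\in\mathbb T^2$, put

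$$K_0=\tfrac12P^2+\tfrac12\big(p-m(\theta)\big)^2+V(\theta),\qquad V(\theta)=\int_0^\theta\sin^{L-1}t\,dt.$$

The equilibria form two circles, $\{\theta=\theta_\pm,\ P=p=0\}$, where $\theta_+=0$ and $\theta_-=\pi$. We write $X_K$ for the Hamiltonian vector field of $K$.

**Lemma 2.** *There are arbitrarily small $\eta_0>0$ that satisfy the hypothesis of Lemma 1(b) and have the following property. Let $X=(\theta,q,P,p):\mathbb T^r\to\mathbb R^4$ be a continuous solution of $\partial_\omega X=\eta_0X_{K_0}(X)$, and let $\theta$ have $\gamma$-Hölder constant at most $M$. Then $X$ is an equilibrium.*

*Proof.* Constants in this proof do not depend on $\eta_0$. Since $\tau>r$, summing the lengths of the excluded intervals shows that, for a small $c_1>0$, every interval $[t,2t]$ contains an $\eta_0$ with
$$|\omega\cdot k+\eta_0|\ge c_1\eta_0(1+|k|)^{-\tau}\qquad(k\in\mathbb Z^r).\tag{2}$$

The function $p$ is constant, and averaging the equation for $q$ gives $p=\langle m(\theta)\rangle$. In the time $\eta_0t$,
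$$\theta''=g(\theta):=(p-m(\theta))m'(\theta)-V'(\theta).$$
If $\theta$ is constant, then $X$ is an equilibrium.

Otherwise $(\theta,P)$ is a non-constant recurrent solution of a planar system. It is therefore periodic, with minimal period $2\pi/\lambda$, say. By density, $(\theta,P)$ maps all of $\mathbb T^r$ to this closed orbit. The phase along the orbit defines a continuous eigenfunction of the linear flow. So the phase equals $k\cdot\psi+\text{const}$, where $k\ne0$ and $\omega\cdot k=\eta_0\lambda$. Hence
$$a:=\operatorname{osc}\theta\le C|k|^{-\gamma},\qquad |p-m(\theta)|\le Ca.$$

The function $\theta'$ solves $w''=g'(\theta)w$, and its consecutive zeros are $\pi/\lambda$ apart. By Sturm comparison, $\lambda^2$ lies in the range along the orbit of
$$-g'=m'^2-(p-m)m''+V''.$$
Thus $\lambda\le C$. By (1), $|k|\to\infty$ and $a\to0$ as $\eta_0\to0$.

From $\langle g(\theta)\rangle=0$ we get
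$$\langle V'(\theta)\rangle=\langle(p-m(\theta))(m'(\theta)-1)\rangle.$$
The right side is $O(a)$, so $d=\max|\theta-\theta_*|$ is small for some $\theta_*\in\pi\mathbb Z$. If $d\ge2a$, the left side has modulus at least $cd^{L-1}$ while the right side is $O(d^{L+1})$. Hence $d<2a$, and $\lambda^2=1+O(a^{L-2})$. It follows that
$$|\omega\cdot k-\eta_0|\le C\eta_0|k|^{-\gamma(L-2)}.$$
For small $\eta_0$ this contradicts (2). ∎

Near either circle of equilibria we use the symplectic coordinates
$$Q=q-P,\qquad p,\qquad x=\theta-\theta_\pm-p,\qquad y=P.$$
Put $\zeta=(p,x,y)$ and $z=x+iy$. Then
$$K_0=V(\theta_\pm)+\tfrac12(x^2+y^2)\pm\tfrac1L(x+p)^L+O(|\zeta|^{L+2}),\tag{3}$$
with an analytic remainder independent of $Q$.

The mean of $(x+p)^L/L$ over rotations of $(x,y)$ is $F_L(p,x^2+y^2)$, where $F_L$ is the polynomial
$$F_L(u,v)=\frac1{2\pi L}\int_0^{2\pi}(u+\sqrt v\cos t)^L\,dt.$$

## 4. A polynomial with two curves of critical points

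Work in the ring $\mathcal R=\mathbb R[\cos Q,\sin Q,u,v]$. Give $u$ weight $1$ and $v$ weight $2$. Consider the ideals
$$I_0=(u,\ \sin Q-v),\qquad I_1=(u-v,\ \cos Q-v),$$
and let $\mathcal C_0,\mathcal C_1$ be their zero curves. The polynomials
$$\Pi_1=\big(u(u-\cos Q)\big)^n,\qquad \Pi_2=\big((v-\sin Q)(v-\cos Q)\big)^n$$
belong to $I_0^n\cap I_1^n$.

Let $\operatorname{rem}G$ be the remainder of $G$ after division by $\Pi_1$ in the variable $u$ and by $\Pi_2$ in the variable $v$. This defines a linear projection. The remainder has weighted degree at most $6n-3$, and $G-\operatorname{rem}G\in(\Pi_1,\Pi_2)$.

**Lemma 3.** *There is $D=D(n)\ge6n$ such that, for every even $L\ge2n$, some $\Phi_0\in\mathcal R$ satisfies:*

1. *$\Phi_0\in I_0^n$ and $\Phi_0-1\in I_1^n$;*
2. *$\Phi_0(Q,u,0)=g(Q)+u^n+u^L/L$, where $g'(Q)=c\,(\sin2Q)^{n-1}$ with $c>0$;*
3. *$\Phi_0-F_L$ has weighted degree at most $D$.*

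*Proof.* Let
$$g(Q)=c'\int_0^{\sin^2Q}(t(1-t))^{n/2-1}dt,$$
normalised by $g(\pi/2)=1$. Then $g=g_0\sin^nQ=1+g_1\cos^nQ$ for some trigonometric polynomials $g_0,g_1$. Define
$$G_0=u^n+(\sin Q-v)^ng_0,\qquad G_1=1+(u-v)^n+(\cos Q-v)^ng_1.$$
Then $G_j-j\in I_j^n$, and both functions equal $g+u^n$ at $v=0$.

The ideal $I_0+I_1$ contains $v$, $\sin Q$ and $\cos Q$, hence $1$. So we can write $1=e_0+e_1$ with $e_j\in I_j^n$. The function $\Psi=e_1G_0+e_0G_1$ satisfies $\Psi-j\in I_j^n$ for $j=0,1$, and equals $g+u^n$ at $v=0$. It does not depend on $L$. Let $D$ be the larger of its weighted degree and $6n$.

Since $F_L(u,0)=u^L/L$, we can write $F_L=\frac1Lu^{L-n}(u-v)^n+vG$ with $G$ a polynomial. Set
$$\Phi_0=\Psi+\tfrac1Lu^{L-n}(u-v)^n+v\,(G-\operatorname{rem}G).$$
Properties 1 and 2 are immediate. Property 3 follows from $\Phi_0-F_L=\Psi-v\operatorname{rem}G$. ∎

We say that a function *vanishes to order $n$* on a set if its derivatives of order less than $n$ vanish there.

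**Lemma 4.** *Fix $\Lambda\ge4$. There are $v_0,C>0$ with the following property. Let $\Phi$ be $2\pi$-periodic in $Q$ and sufficiently $C^{n+2}$-close to $\Phi_0$ on $\{|u|\le\Lambda/2,\ |v|\le1\}$. Suppose $\Phi-\Phi_0$ vanishes to order $n$ on $\mathcal C_0\cup\mathcal C_1$. Then on $\Sigma=\{Q\in\mathbb R,\ |u|\le\Lambda/2,\ |v|\le v_0\}$,*
$$|\nabla\Phi|\le C|\nabla_{Q,u}\Phi|,\qquad|\nabla^2\Phi|\le C|\nabla\Phi|^{1-\frac1{n-1}}.\tag{4}$$

*Proof.* On $v=0$, the gradient $\nabla_{Q,u}\Phi_0$ vanishes only at $u=0$, $Q\in\frac\pi2\mathbb Z$. Away from these points $|\nabla_{Q,u}\Phi|\ge c$ if $v_0$ is small, and (4) is clear.

Each of these points lies on one curve $\mathcal C_j$. Near it, use the coordinates $(Z_1,Z_2,v)$, where $Z_1,Z_2$ are the two listed generators of $I_j$. At fixed $v$, the map $(Q,u)\mapsto Z$ is a local diffeomorphism. Taylor's formula gives
$$\Phi-j=\sum_{|i|=n}Z^i\varphi_i(Z,v),$$
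with the $\varphi_i$ bounded in $C^2$.

By property 2, the form $\sum Z^i\varphi_i(0,0)$ is close to $Z_1^n+c''Z_2^n$ with $c''\ne0$. So in a small fixed neighbourhood,
$$|\nabla_{Q,u}\Phi|\ge c|Z|^{n-1},\qquad|\nabla\Phi|\le C|Z|^{n-1},\qquad|\nabla^2\Phi|\le C|Z|^{n-2}.$$
These inequalities imply (4). ∎

## 5. Realising the polynomial by an analytic Hamiltonian

Write $\xi=(Q,p,x,y)$ and $X_K=\mathbb J\nabla K=(K_p,-K_Q,K_y,-K_x)$. Let $N\xi=(0,0,y,-x)$. The rotations $e^{tN}$ are orthogonal and commute with $\mathbb J$. Put $\Delta=\mu^\ell$ and
$$\mathcal U(\sigma,\Lambda)=\{|\mathrm{Im}\,Q|<\sigma,\ \ |p|<\Lambda\mu,\ \ |x\pm iy|<\Lambda\mu\}\subset(\mathbb C/2\pi\mathbb Z)\times\mathbb C^3.$$
All holomorphic functions below are real at real points.

**Lemma 5.** *Let $K=\frac12(x^2+y^2)+R$, with $R$ holomorphic and $O(\mu^L)$ on $\mathcal U(\sigma,2\Lambda)$, where $\sigma\ge1$. For small $\mu$ there are a holomorphic map $U$ and a holomorphic function $F$ on $\mathcal U(\sigma-\Delta,\Lambda)$ such that*
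$$X_K(U(\xi))=DU(\xi)N\xi+\mathbb J\nabla F(\xi).\tag{5}$$
*The function $F$ depends on $(x,y)$ only through $x^2+y^2$. Moreover*
$$U-\mathrm{id}=O(\mu^{L-\ell}),\qquad F(\xi)=\langle R(e^{tN}\xi)\rangle_t+O(\mu^{L+1}).$$
*The derivative of $F$ with respect to $R$, in the direction $\hat R$, is $\langle\hat R(U(e^{tN}\xi))\rangle_t$.*

*Proof.* Put $R_t=R\circ e^{tN}$. Within distance $c\Delta$ of the smaller domain, Cauchy's estimates give
$$\nabla R_t=O(\mu^{L-\ell})=O(\mu\Delta),\qquad\nabla^2R_t=O(\mu^{L-2\ell})=O(\mu).$$
By the contraction principle, the equation
$$\dot\varphi=\mathbb J\nabla R_t(\xi+\varphi)-\langle\mathbb J\nabla R_t(\xi+\varphi)\rangle_t$$
has a unique $2\pi$-periodic solution $\varphi(t;\xi)$ with zero mean and $|\varphi|\le c\Delta$. This solution is holomorphic in $\xi$ and $R$, and $\varphi,\dot\varphi=O(\mu^{L-\ell})$. Define
$$U(\xi)=\xi+\varphi(0;\xi),\qquad F(\xi)=\big\langle R_t(\xi+\varphi)+\tfrac12\varphi\cdot\mathbb J\dot\varphi\big\rangle_t.$$
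The estimates follow, because $2(L-\ell)\ge L+1$.

The vector $\nabla R_t(\xi+\varphi)+\mathbb J\dot\varphi$ does not depend on $t$. So the expression defining $F$ is stationary under variations of $\varphi$ with zero mean. Hence $\nabla F=\langle\nabla R_t(\xi+\varphi)\rangle_t$, and the derivative in the direction $\hat R$ is $\langle\hat R_t(\xi+\varphi)\rangle_t$.

Uniqueness gives $\varphi(t;e^{t'N}\xi)=e^{t'N}\varphi(t+t';\xi)$. Thus $F$ is rotation invariant, and its power series in $x\pm iy$ involves only their product. Also
$$U(e^{tN}\xi)=e^{tN}(\xi+\varphi(t;\xi)).$$
This gives the stated formula for the derivative in $R$. Differentiating the same identity at $t=0$ gives (5). ∎

Let $\mathcal P_\sigma$ be the space of polynomials in $(u,v)$ of weighted degree at most $D$, whose coefficients are bounded holomorphic $2\pi$-periodic functions on $|\mathrm{Im}\,Q|<\sigma$. Its norm $|\cdot|_\sigma$ is the largest supremum of a coefficient.

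Put $c_-=V/V(\pi)$ and $c_+=1-c_-$. Then $c_\pm=1+O((\theta-\theta_\pm)^L)$. For $w=(w_+,w_-)\in\mathcal P_\sigma^2$ define
$$W[w]=\mu^L\sum_\pm c_\pm(\theta)\;w_\pm\!\Big(q-P,\ \frac p\mu,\ \frac{P^2+(p-m(\theta))^2}{\mu^2}\Big).\tag{6}$$
This function is holomorphic wherever $|\mathrm{Im}(q-P)|<\sigma$. Since $L>D$, it is $O(\mu|w|_\sigma)$ on every bounded part of that region.

Let $w^0_\pm=\pm(\Phi_0-F_L)$. From now on, $u=p/\mu$ and $v=(x^2+y^2)/\mu^2$.

**Proposition 6.** *Let $\sigma_*\ge1$ and $\Lambda\ge4\cosh(\sigma_*+2)$. For small $\mu$ there is $w$ with $|w-w^0|_{\sigma_*}\le1$ for which the following holds. Near each $\theta_\pm$, Lemma 5 applies to $K_0+W[w]-V(\theta_\pm)$ and gives*
$$F=\mu^L(\pm\Phi_\pm+E_\pm)(Q,u,v).$$
*Here $\Phi_\pm$ satisfies (4) uniformly in $\mu$, and $E_\pm\in\mathcal P_{\sigma_*}$ satisfies $|E_\pm|_{\sigma_*}\le\exp(-c\mu^{-\ell})$.*

*Proof.* Let $\sigma_*\le\sigma\le\sigma_*+2$. In the chart at $\theta_\pm$, on $\mathcal U(\sigma,2\Lambda)$,
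$$W[w]=\mu^L\big(w_\pm(Q,u,v)+O(\mu^L|w|_\sigma)\big).\tag{7}$$
By (3), Lemma 5 applies whenever $|w-w^0|_\sigma\le1$. Write $\mathcal F_\pm(w)=\mu^{-L}F$, regarded as a function on
$$\{|\mathrm{Im}\,Q|<\sigma-\Delta,\ |u|<\Lambda,\ |v|<\Lambda^2\}.$$
By uniqueness of $\varphi$, this definition is compatible with decreasing $\sigma$.

For $w,\tilde w$ in the unit ball about $w^0$ we have
$$\mathcal F_\pm(w)=\pm F_L+w_\pm+O(\mu),\tag{8}$$
$$\mathcal F_\pm(\tilde w)-\mathcal F_\pm(w)=(\tilde w-w)_\pm+O(\mu|\tilde w-w|_\sigma).\tag{9}$$
Equation (8) follows from (3), (7) and Lemma 5.

To prove (9), note that the derivative of $\mathcal F_\pm$ in a direction $\hat w$ is $\mu^{-L}\langle W[\hat w](U(e^{tN}\xi))\rangle_t$. By Cauchy's estimate, replacing $U$ by the identity changes this by
$$O(\mu^{L-\ell}\Delta^{-1}|\hat w|_\sigma)=O(\mu|\hat w|_\sigma).$$
Now apply (7) and integrate along the segment from $w$ to $\tilde w$.

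The operator $\operatorname{rem}$ extends to bounded holomorphic functions on these domains. Indeed, the remainder in $u$ is
$$\frac1{2\pi i}\oint_{|u'|=\Lambda/2}G(u')\,\frac{\Pi_1(u')-\Pi_1(u)}{(u'-u)\,\Pi_1(u')}\,du',$$
and likewise in $v$. All roots of $\Pi_1,\Pi_2$ have modulus at most $\Lambda/4$. So $\operatorname{rem}$ is uniformly bounded and loses no width in $Q$.

Put $\sigma_k=\sigma_*+2-k\Delta$ and define
$$E^k_\pm=\operatorname{rem}\big(\mathcal F_\pm(w^k)\mp\Phi_0\big)\in\mathcal P_{\sigma_{k+1}},\qquad w^{k+1}=w^k-E^k.$$
By (8), $|E^0|_{\sigma_1}\le C\mu$. Since $\operatorname{rem}E^k=E^k$,
$$E^{k+1}=\operatorname{rem}\big(\mathcal F(w^{k+1})-\mathcal F(w^k)+E^k\big).$$
By (9), for small $\mu$,
$$|E^{k+1}|_{\sigma_{k+2}}\le C\mu|E^k|_{\sigma_{k+1}}\le\tfrac12|E^k|_{\sigma_{k+1}}.$$
In particular, all iterates stay within $O(\mu)$ of $w^0$.

Stop at $k=\lfloor1/\Delta\rfloor$. Put $w=w^k$, $E=E^k$ and $\pm\Phi_\pm=\mathcal F_\pm(w)-E_\pm$. The bound on $E$ follows. The difference $\Phi_\pm-\Phi_0$ is $O(\mu)$ on the complex domain and lies in the holomorphic ideal generated by $\Pi_1,\Pi_2$. It therefore vanishes to order $n$ on both curves, and Lemma 4 applies. ∎

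## 6. Proof of Theorem A

### The perturbation

We use the variables $(\theta,q,P,p)=(\beta_1,\beta_2,B_1/\eta,B_2/\eta)$. Then
$$\eta^2K_0-\tfrac12(B_1^2+B_2^2)=-\eta B_2\,m(\beta_1)+\eta^2\big(\tfrac12m^2+V\big)(\beta_1).$$
Fix $\eta_0$ as in Lemma 2, so small that this function has norm less than $\epsilon/2$ for all $\eta\in[\eta_0/2,2\eta_0]$.

Put $\sigma_*=\rho+2\rho/\eta_0$. Fix $\Lambda$ as in Proposition 6 and with $\Lambda>4C_1$. Here $C_1\ge1$ is the constant of Step 2 below, which does not depend on $\Lambda$. Let $K=K_0+W$, with $W=W[w]$ given by the proposition.

By Dirichlet's theorem there is $0\ne k\in\mathbb Z^2\times\{0\}$ with $|k|\le C\mu^{-2/\kappa}$ and $|\omega\cdot k|\le\mu^{2/\kappa}$. By (1), $|\omega\cdot k|\ge c\mu^{2\tau/\kappa}$. So a suitable integer multiple $\nu$ of $k$ satisfies
$$|\omega\cdot\nu-\eta_0|\le\mu^{2/\kappa},\qquad|\nu|\le C\mu^{-2(\tau+1)/\kappa}\le C\mu^{2-\ell}.$$

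Set $\eta=\omega\cdot\nu$ and $\delta=\exp(-\mu^{1-\ell})$. As $\mu\to0$,
$$\delta e^{2\rho|\nu|}\to0,\qquad|E_\pm|_{\sigma_*}=o(\delta).\tag{10}$$
Define
$$f=\eta^2K-\tfrac12(B_1^2+B_2^2)+\eta\delta B_1\cos(\nu\cdot\alpha).$$
By (6) and (10), $\|f\|_\rho<\epsilon$ for small $\mu$.

Suppose that $h+f$ has an $\omega$-torus of class $(\gamma,M)$ along a sequence $\mu\to0$. Let a prime denote $\eta^{-1}\partial_\omega$. The function $X=(\theta,q,P,p)$ on the torus has uniformly bounded Hölder constant and satisfies
$$X'=X_K(X)+\delta\cos(\nu\cdot\alpha)\,\mathbf e.\tag{11}$$
Here $\mathbf e$ is the unit vector in the direction $\theta$. In the local coordinates it is the unit vector in the direction $x$.

### Step 1. The torus is near an equilibrium

Normalise $\theta(0)$ and $q(0)$ modulo $2\pi$. By Arzelà–Ascoli, a subsequence of the maps $X$ converges uniformly. Since $W\to0$ in $C^1$ on the relevant compact set, the limit satisfies the hypotheses of Lemma 2.

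So $\sup|\zeta|\to0$ in one of the two charts. We work in that chart and drop the subscripts from $\Phi_\pm$ and $E_\pm$.

### Step 2. The torus lies at scale $\mu$

Let $d=\max(\mu,\sup|\zeta|)$. A monomial of weighted degree $j\le L-1$ in (6) has gradient $O(\mu^{L-j}d^{j-1})$ on the torus. Hence $\nabla W=O(\mu d^{L-2})$ there. The constant depends on $|w^0|_{\sigma_*}+1$, but not on $\Lambda$.

By (3) and (11),
$$\partial_\omega p=O(d^{L-1}),\qquad\partial_\omega z+i\eta_0z=O(d^{L-1}+\delta+\mu^{2/\kappa}).$$
Both right sides are $O(d^{2/\kappa})$. Lemma 1 gives
$$\operatorname{osc}p+\sup|z|\le Cd^2.$$

If $d>\mu$, it follows that $p$ has constant sign and $|p|=d+O(d^2)$. Moreover
$$Q'=\pm p^{L-1}+O(d^L+\mu d^{L-2}).$$
Since $\langle Q'\rangle=0$ and $d\to0$, we obtain $d\le C_1\mu$, with $C_1\ge1$ independent of $\Lambda$. In either case,
$$|\zeta|\le C_1\mu,\qquad |z|\le C\mu^2.\tag{12}$$

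### Step 3. The nonlinear terms are negligible compared with the forcing

Put $\vartheta=\mu^{L-\ell-1}$, so that $\vartheta=o(\mu)$. On the real part of $\mathcal U(1,\Lambda/2)$, Cauchy's estimate gives $DU=I+O(\vartheta)$. Thus $U$ is a diffeomorphism there, and its image contains the real part of $\mathcal U(1,\Lambda/4)$.

By (12), we may define $\xi(\psi)=U^{-1}(X(\psi))$. It has uniformly bounded Hölder constant. From now on, $Q,p,z,u,v$ refer to $\xi$. By (12) and the bound on $U-\mathrm{id}$, the map $Y=(Q,u,v)$ takes values in $\Sigma$.

Set
$$G=\max_\psi|\nabla F(\xi(\psi))|,\qquad b=\max_\psi|\nabla\Phi(Y(\psi))|.$$
The number $b$ is bounded. Proposition 6 and (10) give
$$G\le C\mu^{L-1}(b+\delta).\tag{13}$$
Equations (5) and (11) give
$$\xi'=N\xi+\mathbb J\nabla F(\xi)+\delta\cos(\nu\cdot\alpha)\,\mathbf e+O\big(\vartheta(G+\delta)\big).\tag{14}$$

**Claim: $G=o(\delta)$.**

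If $b\le\delta$, this follows from (13). So assume $b>\delta$. Then $G+\delta\le C\min(b,\mu^{L-1})$.

By (14), the derivatives of $Q$, $p$ and $|z|^2$ along the flow are $O(G+\delta)$. Lemma 1 yields
$$\operatorname{osc}Y\le C\mu^{-2}(G+\delta)^\kappa\le C\mu^{-2+(L-1)\kappa/2}\,b^{\kappa/2}=o\big(b^{1/(n-1)}\big).$$

The second inequality in (4) says that $|\nabla\Phi|^{1/(n-1)}$ is Lipschitz on the convex set $\Sigma$. Hence $|\nabla\Phi|\le2b$ on the convex hull of the range of $Y$. Applying that inequality again,
$$\operatorname{osc}\nabla\Phi(Y)\le Cb^{1-1/(n-1)}\operatorname{osc}Y=o(b).$$
The first inequality in (4), at a point where $b$ is attained, now gives
$$|\langle\nabla_{Q,u}\Phi(Y)\rangle|\ge cb.$$
Since $|E|_{\sigma_*}=o(\delta)=o(b)$, we conclude that $|\langle F_Q\rangle|+|\langle F_p\rangle|\ge c\mu^Lb$.

Average the $Q$ and $p$ components of (14). The terms $N\xi$ and $\mathbf e$ do not contribute, so
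$$c\mu^Lb\le C\vartheta(G+\delta)\le C\vartheta\mu^{L-1}b+C\vartheta\delta.$$
As $\vartheta=o(\mu)$, this gives $b\le C\mu^{-\ell-1}\delta$. By (13), $G\le C\mu^{L-\ell-2}\delta=o(\delta)$. The claim is proved.

### Step 4. Resonance

Equation (14) now gives, uniformly on the torus,
$$z'=-iz+\delta\cos(\nu\cdot\alpha)+o(\delta).$$
Because $\eta=\omega\cdot\nu$, we have $(ze^{i\nu\cdot\psi})'=(z'+iz)e^{i\nu\cdot\psi}$. The left side has zero mean, so
$$\big\langle e^{i\nu\cdot\psi}\cos(\nu\cdot\alpha(\psi))\big\rangle\to0.\tag{15}$$

Write $\alpha=\psi+a(\psi)$. Hamilton's equations give
$$\partial_\omega a=SA,\qquad\partial_\omega A=\eta\delta B_1\,\nu\sin(\nu\cdot\alpha).$$
Hence $|\partial_\omega^2a|\le C\delta|\nu|$. By Lemma 1,
$$\operatorname{osc}(\nu\cdot a)\le C|\nu|(\delta|\nu|)^\kappa\to0.$$
So the modulus of the mean in (15) tends to $1/2$, a contradiction. Therefore $h+f$ has no $\omega$-torus of class $(\gamma,M)$ when $\mu$ is small.

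### Openness

By Arzelà–Ascoli, the perturbations that admit an $\omega$-torus of class $(\gamma,M)$ form a closed set in the $C^1$ topology on $\{|A_i|,|B_i|\le1\}$. So non-existence holds in a neighbourhood of $f$. Fejér means of the Fourier–Taylor series of $f$ converge to $f$ in this topology and do not increase $\|f\|_\rho$. They give the polynomial example. ∎

## 7. Proof of the Corollary

For $j\ge2$, let $f_j$ be a perturbation constructed in Section 6 for the class $(1/j,j)$. Its norm can be taken as small as we like. Any fixed class $(\gamma,M)$ is contained in the class $(1/j,j)$ for large $j$.

**Part 1.** Put $\varepsilon_j=4^{-j}$ and take $\rho=3$. Let $\chi$ be a cut-off of smaller Gevrey index than the prescribed one, equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. With $e_2$ the second coordinate vector, define
$$f=-B_2+g,\qquad g=\sum_j\varepsilon_j^{-1}\chi(B_2/\varepsilon_j-1)\,f_j(\alpha,\beta,B-\varepsilon_je_2).$$
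The terms have disjoint supports. If the norms $\|f_j\|_3$ are small enough, the series converges in the prescribed Gevrey class and $|\partial_{B_2}g|\le\frac1{16}$.

In the slab $|B_2-\varepsilon_j|<\varepsilon_j/8$, the Hamiltonian $h+\varepsilon_jf$ is a translate of $h+f_j$, up to a constant. It therefore suffices to show that any torus of class $(1/j,j)$ lies in this slab.

The velocity $\dot\beta_2=B_2-\varepsilon_j+\varepsilon_j\partial_{B_2}g$ has zero mean. So $|B_2-\varepsilon_j|\le\varepsilon_j/16$ at some point of the torus. Choose $d_j$ with $jd_j^{1/j}<\varepsilon_j/32$. Choose $T_j$ so that orbit segments of the linear flow of duration $T_j$ are $d_j$-dense.

In the slab, $|\dot B_2|\le C\|f_j\|_3$. We may require $C\|f_j\|_3T_j<\varepsilon_j/32$. Then $|B_2-\varepsilon_j|<3\varepsilon_j/32$ on a $d_j$-dense set. The Hölder bound now puts the whole torus in the slab.

**Part 2.** If $S$ is diagonal, Section 6 uses only the equations for $\alpha_i,\beta_i,A_i,B_i$ with $i=1,2$. Its conclusion is therefore unaffected by adding any function of the other variables.

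Construct $f_j$ using the indices $1,2$ for odd $j$, and $3,4$ for even $j$. Choose smooth cut-offs $\chi_j(\varepsilon)$ equal to $1$ for $2^{-j-1}\le|\varepsilon|\le2^{-j}$. Support them in small enough neighbourhoods of these sets that cut-offs of the same parity have disjoint supports. If $\|f_j\|_\rho\to0$ fast enough, then $f_\varepsilon=\sum_j\chi_j(\varepsilon)f_j$ has the required properties. ∎

## 8. Proof of Theorem B

We may assume $s=2$ and, after rescaling time, $\omega_1=1$. The notation of this section is independent of Sections 2–7.

Let $b_1,\dots,b_4$ be the points of $\{0,\pi\}^2$. Near $b_i$ write $\xi=\beta-b_i$, and let $\chi_i$ be a cut-off supported near $b_i$ and equal to $1$ in a neighbourhood of it. Choose real $g_1,g_2\in C^\infty(\mathbb T^2)$ with
$$g_1+ig_2=\tfrac12(\xi_1+i\xi_2)^2\quad\text{near each }b_i.$$

Choose $v\in C^\infty(\mathbb T)$ whose only critical points are $0$ and $\pi$, with $v''=\frac12$ near $0$ and $v''=-\frac12$ near $\pi$. Put
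$$V=v(\beta_1)+v(\beta_2)+\tfrac12\sum_ie_i\chi_i|\xi|^2.$$
The parameters $e_i$ range over a small fixed interval about $0$, so that the $b_i$ are the only critical points of $V$. All estimates below are uniform in the $e_i$.

### Averaging

Consider the time-periodic potential
$$F(t,\beta)=\varepsilon(g_1\cos t+g_2\sin t)-\tfrac{\varepsilon^2}4\big(|\nabla g_1|^2+|\nabla g_2|^2\big)+\varepsilon^4Z(\beta),$$
where $Z$ is to be chosen. Put $T=g_1\sin t-g_2\cos t$ and $B=\dot\beta+\varepsilon\nabla T$. The Hamiltonian becomes
$$\tfrac12|B|^2-\varepsilon B\cdot\nabla T+\tfrac{\varepsilon^2}2\big(|\nabla T|^2-\langle|\nabla T|^2\rangle_t\big)+\varepsilon^4Z.$$

Every term has degree at least $2$ in $(B,\varepsilon)$. Lie-series averaging, with zero-mean generating functions of degrees $2,\dots,10$, removes the time dependence up to degree $10$. These generating functions are divisible by $\varepsilon$. The normal form is even in $\varepsilon$, because of the symmetry $(\varepsilon,t)\mapsto(-\varepsilon,t+\pi)$.

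Its part of degree $3$ is $\varepsilon^2\mathcal A\cdot B$, where $\mathcal A=\pm\frac12[\nabla g_1,\nabla g_2]$. The sign will play no role. The second harmonics contribute nothing to this part, since they depend only on $\beta$ and so Poisson commute. The new Hamiltonian is therefore
$$\tfrac12|B+\varepsilon^2\mathcal A|^2+\varepsilon^4(Z+Z_*)+R_1+R_2.\tag{16}$$
Here:

* $Z_*$ depends only on $g_1,g_2$;
* $R_1$ is a polynomial in $(B,\varepsilon)$ in the ideal generated by $\varepsilon^2B_iB_j$, $\varepsilon^4B_i$ and $\varepsilon^6$;
* $R_2$ is smooth and vanishes to order $11$ at $(B,\varepsilon)=0$.

Choose $Z=V-Z_*$. Near $b_i$, every function in this computation is a quadratic form in $(\xi,B)$, up to an additive constant. So the force $-\nabla F$ and the change of variables are linear there, and $\mathcal A=\pm\xi^\perp$.

In particular $\operatorname{curl}\mathcal A=\pm2$ near $b_i$. This gyroscopic term is the one eliminated by the parity hypothesis of [CG2].

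### Confined solutions stay in the linear regions

Allow an additional force of size at most $\varepsilon^5$. Suppose a solution stays in a ball of radius $c_*\le1$ for all $t\ge0$. Since $\ddot\beta=O(\varepsilon)$, Landau's inequality gives $\dot\beta=O(\sqrt\varepsilon)$. Thus (16) applies, and the new angle differs from the old one by $O(\varepsilon)$.

In the new variables,
$$\dot\beta=B+O(\varepsilon^2),\qquad\dot B=O(\varepsilon^2|B|+\varepsilon^4).$$
Suppose $|B|/\varepsilon^2$ were large at some time. Then $B$ would stay nearly constant for a time $c\varepsilon^{-2}$, and $\beta$ would leave the ball. Hence $|B|\le C\varepsilon^2$.

In the time $\varepsilon^2t$, with $w=\varepsilon^{-2}B+\mathcal A$, the equations read
$$\beta'=w+O(\varepsilon),\qquad w'=\pm(\operatorname{curl}\mathcal A)\,w^\perp-\nabla V+O(\varepsilon).\tag{17}$$
So $w'$ is bounded. Integrating the first equation over a time $\sqrt{c_*}$ gives $|w|\le C\sqrt{c_*}$ for small $\varepsilon$. Integrating the second over a unit time then gives $|\nabla V(\beta)|\le C\sqrt{c_*}$.

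Fix $c_*$ small, independently of $\varepsilon$. The solution then stays in a neighbourhood of one $b_i$ on which $-\nabla F$ is linear and $\chi_i=1$.

### Tuning and resonance

Near $b_i$, the frequencies $\lambda$ of the limit system (17) solve
$$(\lambda^2-k_1)(\lambda^2-k_2)=4\lambda^2,\qquad k_1,k_2\in\{e_i+\tfrac12,\ e_i-\tfrac12\}.$$
In all cases there is a simple largest positive root $\lambda_i$, and it is strictly increasing in $e_i$.

In the variables $(\xi,w)$, the monodromy of the exact linear equation is $I+2\pi\varepsilon^2(M_i+O(\varepsilon))$, where $M_i$ is the matrix of the limit system. The spectrum of the monodromy is symmetric with respect to the unit circle. So the simple multiplier corresponding to $\lambda_i$ lies on that circle. It has the form $e^{2\pi i\Omega_i}$, where $\Omega_i=\varepsilon^2(\lambda_i+O(\varepsilon))$ is real and continuous in $e_i$.

The set $\{\omega\cdot\nu:\nu\in\mathbb Z^r\}$ is dense in $\mathbb R$. For each small $\varepsilon$ we can therefore choose the four parameters independently so that $\Omega_i=\omega\cdot\nu_i$.

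Let $e^{i\Omega_it}y_i(t)$ be the corresponding Floquet solution, and put
$$X_i(\alpha)=\mathrm{Re}\big(e^{i\nu_i\cdot\alpha}y_i(\alpha_1)\big).$$
This function is not identically zero. Along every line $\alpha=\alpha_0+\omega t$, it solves the linear equation $\ddot\xi=-\nabla F(\alpha_1,b_i+\xi)$. Define
$$f(\alpha,\beta)=F(\alpha_1,\beta)-\delta\sum_i\chi_i(\beta)\,X_i(\alpha)\cdot\xi.$$
Take $\delta>0$ so small that the added force is at most $\varepsilon^5$, and that $f\to0$ in $C^\infty$ as $\varepsilon\to0$.

A confined solution stays in the linear region of some $b_i$. There
$$\frac d{dt}\big(X_i\cdot\dot\xi-\dot X_i\cdot\xi\big)=\delta|X_i|^2.$$
The expression in parentheses is bounded, while the right side has positive time average. So no confined solution exists.

Finally, the potentials that admit a solution confined to a closed ball of radius $c_*$ form a closed set in $C^2$. Indeed, Landau's inequality keeps the initial data in a compact set. We may therefore replace each $f$ by a nearby trigonometric polynomial. ∎

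## References

[BK] D. Bernstein, A. Katok, *Birkhoff periodic orbits for small perturbations of completely integrable Hamiltonian systems with convex Hamiltonians*, Invent. Math. 88 (1987).

[C] C.-Q. Cheng, *Birkhoff–Kolmogorov–Arnold–Moser tori in convex Hamiltonian systems*, Comm. Math. Phys. 177 (1996).

[CFG] L. Corsi, R. Feola, G. Gentile, *Lower-dimensional invariant tori for perturbations of a class of non-convex Hamiltonian functions*, arXiv:1209.2893.

[CG1] L. Corsi, G. Gentile, *Oscillator synchronisation under arbitrary quasi-periodic forcing*, Comm. Math. Phys. 316 (2012).

[CG2] L. Corsi, G. Gentile, *Resonant tori of arbitrary codimension for quasi-periodically forced systems*, arXiv:1403.2872.

[CKLY] F. Cong, T. Küpper, Y. Li, J. You, *KAM-type theorem on resonant surfaces for nearly integrable Hamiltonian systems*, J. Nonlinear Sci. 10 (2000).

[CW] C.-Q. Cheng, S. Wang, *The surviving of lower dimensional tori from a resonant torus of Hamiltonian systems*, J. Differential Equations 155 (1999).

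[GG1] G. Gallavotti, G. Gentile, *Hyperbolic low-dimensional invariant tori and summations of divergent series*, arXiv:math-ph/0107012.

[GG2] G. Gentile, G. Gallavotti, *Degenerate elliptic resonances*, arXiv:math/0405420.

[KL] O. Kirillov, M. Levi, *A Coriolis force in an inertial frame*, Nonlinearity 30 (2017).

[KP] T. Kappeler, J. Pöschel, *KdV & KAM*, Springer, 2003.

[M] J. Moser, *Periodic orbits near an equilibrium and a theorem by Alan Weinstein*, Comm. Pure Appl. Math. 29 (1976).

[N] A. I. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).

[PK] P. I. Plotnikov, I. V. Kuznetsov, *Kolmogorov's theorem for low-dimensional invariant tori of Hamiltonian systems*, Dokl. Math. 84 (2011).

[QLY] W. Qian, Y. Li, X. Yang, *Quasiperiodic Poincaré persistence at high degeneracy*, arXiv:2111.11619.

[T] D. V. Treshchev, *A mechanism for the destruction of resonance tori in Hamiltonian systems*, Mat. Sb. 180 (1989).

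[Tr] F. Trujillo, *Surviving lower dimensional invariant tori of a resonant torus with any number of resonances*, arXiv:2109.10064.
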